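\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\bS}{\mathbf{\Sigma}}
\newcommand{\bP}{\mathbf{\Pi}}
\newcommand{\bD}{\mathbf{\Delta}}
\newcommand{\dec}{\mathrm{dec}}
\newcommand{\lh}{\mathrm{lh}}
\newcommand{\cat}{{}^\smallfrown}

\begin{document}

\title{Decomposing Borel functions by Baire category}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary 03E15, 54H05, 26A21}

\begin{abstract}
We give a short proof of the theorem of Ding, Kihara, Semmes and Zhao on decomposing functions of Baire class $2$. The same argument establishes the Decomposability Conjecture at every finite level, for all analytic domains.
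\end{abstract}
\maketitle

\section{Introduction}

Luzin asked whether every Borel function is continuous on each piece of some countable partition of its domain. The answer is no, even in Baire class $1$. By work of Solecki \cite{solecki} and of Pawlikowski and Sabok \cite{PS}, a Borel function on an analytic space has no such partition exactly when the Pawlikowski function embeds into it. A finer problem is to recognize when the pieces can be chosen of a given Borel rank.

For $f:X\to Y$, the notation $f\in\dec(\bS^0_k,\bD^0_n)$ means that $X$ has a countable partition into $\bD^0_n$ sets on each of which $f$ is $\bS^0_k$-measurable. The notation $f^{-1}\bS^0_m\subseteq\bS^0_n$ means that preimages of $\bS^0_m$ sets are $\bS^0_n$. The first link between the two conditions was found by Jayne and Rogers.

\begin{theorem}[Jayne--Rogers \cite{JR}]\label{JR}
A function $f$ from an analytic space to a separable metrizable space satisfies $f^{-1}\bS^0_2\subseteq\bS^0_2$ if and only if $f\in\dec(\bS^0_1,\bD^0_2)$.
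\end{theorem}

Several authors proposed the following extension.

\medskip\noindent
{\bf The Decomposability Conjecture} (see \cite{andretta,motto_ros,PS}). If $X$ is analytic, $Y$ is separable metrizable, and $2\le m\le n<\omega$, then every $f:X\to Y$ satisfies
$$f^{-1}\bS^0_m\subseteq\bS^0_n\iff f\in\dec(\bS^0_{n-m+1},\bD^0_n).$$

Semmes \cite{semmes} settled the case $n=3$ for $X=Y=\omega^\omega$, and his result was later extended as follows.

\begin{theorem}[Ding--Kihara--Semmes--Zhao \cite{DKSZ}]\label{DKSZ}
The conjecture holds when $X$ is Polish and $m\le n=3$.
\end{theorem}

The proof in \cite{DKSZ} treats $m=2$ and $m=3$ by separate priority constructions, each of which builds a Cantor scheme subject to eleven inductive conditions. For general $m$ and $n$, Kihara \cite{kihara} obtained decompositions from the Shore--Slaman join theorem, assuming that codes of preimages can be found continuously. Gregoriades, Kihara and Ng \cite{GKN} removed this assumption and showed that $f^{-1}\bS^0_m\subseteq\bS^0_n$ implies $f\in\dec(\bS^0_{n-m+1},\bD^0_{n+1})$, which misses the conjecture by one level in the rank of the pieces. Day and Marks announced a solution assuming projective determinacy \cite{marks}; we have not seen a written account of it.

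We prove Theorem~\ref{DKSZ} by a direct Baire category argument. The argument makes no use of the value of $n$ and needs $X$ only to be analytic, so it gives the following, in ZFC.

\begin{theorem}\label{main}
The Decomposability Conjecture is true. In particular, Theorems~\ref{JR} and~\ref{DKSZ} hold.
\end{theorem}

Here is the idea for $m=2$. Choose a $\bS^0_n$ description of $f^{-1}(C)$ that depends in a Borel way on the closed set $C$. Take $C$ generic for a topology in which one may promise that finitely many given points belong to $C$. The only way to guarantee $f(x)\in C$ is to have $f(x)$ among the promised points. By compactness, the existence of a promise that guarantees a given $\bP^0_{n-1}$ statement about $x$ is itself a $\bP^0_{n-1}$ property of $x$. This yields both the pieces and the values of $f$ on them. For general $m$ the same step is taken $m-1$ times.

Several ideas are borrowed. The topology is a version of Kumabe--Slaman forcing, and the compactness argument adapts the one used for that forcing by Shore and Slaman \cite{SS}. Kihara \cite{kihara} brought their theorem to this problem, and our map $g^*$ plays the role of the Turing jump in his argument. The use of Louveau's separation theorem \cite{louveau} to choose the descriptions comes from \cite{GKN}. The new point is to run the compactness argument uniformly in $x$, in the manner of the Montgomery--Novikov theorem on category quantifiers (see \cite{kechris}). This keeps track of the rank of the pieces, which is lost in passing to Turing degrees.

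Theorem~\ref{main} is proved in Section 3. We use no earlier decomposition theorem and no degree theory. The only non-elementary ingredient is Louveau's theorem on sets with sections of bounded rank. We state it in Section 2 and recall its short proof in Section 4.

\section{Preliminaries}

Spaces are separable metrizable, apart from one auxiliary topology in each of Sections 3 and 4. A space is \emph{analytic} if it is homeomorphic to an analytic subset of a Polish space. We write $A^c$ for the complement of $A$, $\lh(s)$ for the length of a sequence $s$, and $s\cat u$ for concatenation.

A $\bS^0_k$-measurable function pulls $\bS^0_m$ sets back to $\bS^0_{k+m-1}$ sets. In any topological space, Borel sets have the Baire property, so a non-meager Borel set is comeager in some non-empty open set \cite[Section 8]{kechris}.

\begin{proposition}[folklore]\label{cover}
Let $n\ge2$. If countably many $\bS^0_n$ sets cover $X$, and $f$ is $\bS^0_k$-measurable on each of them, then $f\in\dec(\bS^0_k,\bD^0_n)$.
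\end{proposition}

\begin{proof}
Write the given sets as unions of $\bP^0_{n-1}$ sets, list all of these as $X_0,X_1,\dots$, and take the partition into the sets $X_j\setminus\bigcup_{i<j}X_i$.
\end{proof}

We need the Borel hierarchy of $X$ with a parameter from a Polish space $W$. A subset of $W\times X$ is $\bS^W_1$ if it is a countable union of sets $A\times U$, with $A\subseteq W$ Borel and $U\subseteq X$ open. The $\bP^W_k$ sets are the complements of the $\bS^W_k$ sets, and the $\bS^W_{k+1}$ sets are the countable unions of $\bP^W_k$ sets. As usual, $\bS^W_k$ is closed under countable unions and finite intersections, and $\bS^W_k\cup\bP^W_k\subseteq\bS^W_{k+1}$. If $W$ is a point, these are the ordinary Borel classes of $X$.

\begin{definition}
A function $g:W\times X\to Y$ is {\bf $\bS^W_k$-measurable on} $D$ if, for each open $V\subseteq Y$, the set $g^{-1}(V)$ agrees on $D$ with a $\bS^W_k$ set. We write $g\in\dec^W(k,n)$ if $W\times X$ is covered by countably many $\bS^W_n$ sets on each of which $g$ is $\bS^W_k$-measurable.
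\end{definition}

\begin{theorem}[Louveau \cite{louveau}]\label{louveau}
Let $W,X$ be Polish, let $A,B\subseteq W\times X$ be analytic, and let $1\le n<\omega$. Suppose that for each $w\in W$ some $\bS^0_n$ set contains the section $A_w$ and misses $B_w$. Then some $\bS^W_n$ set contains $A$ and misses $B$.
\end{theorem}

\begin{corollary}\label{uniform}
Let $W$ be Polish, $X$ analytic, and $g:W\times X\to Y$ Borel. If each $g_w=g(w,\cdot)$ is $\bS^0_n$-measurable, then $g$ is $\bS^W_n$-measurable.
\end{corollary}

\begin{proof}
Embed $X$ in a Polish space $\hat X$. For open $V\subseteq Y$, apply Theorem~\ref{louveau} to the analytic subsets $g^{-1}(V)$ and $g^{-1}(V^c)$ of $W\times\hat X$, and intersect the resulting set with $W\times X$.
\end{proof}

\section{The decomposability conjecture for $m\le n<\omega$}

Fix an analytic space $X$, a Polish space $W$, and a non-empty compact space $Y$. Put $M=\omega\times Y$. Let $\mathcal B$ be a countable base of $M$ consisting of open sets with compact closure, with $\emptyset\in\mathcal B$. Give $\mathcal B$ the discrete topology, and let $Z$ be the Polish space $\mathcal B^\omega$. For $z\in Z$ and $u\in\mathcal B^{<\omega}$ put
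$$O_z=\bigcup_{l<\omega}z(l),\qquad K_u=\bigcup_{l<\lh(u)}\overline{u(l)}.$$
Thus $O_z$ is open and $K_u$ is compact. For $s\in\mathcal B^{<\omega}$ and finite $E\subseteq M$ put
$$[s,E]=\{z\in Z: s\subseteq z\text{ and }E\cap\overline{z(l)}=\emptyset\text{ for all }l\ge\lh(s)\}.$$
This set is closed in $Z$. It is non-empty, since it contains $s$ followed by empty sets. Clearly
\begin{equation}\label{meet}
[s,E]\cap[s\cat u,E']=
\begin{cases}
[s\cat u,E\cup E']&\text{if }E\cap K_u=\emptyset,\\
\emptyset&\text{otherwise.}
\end{cases}
\end{equation}
Hence the sets $[s,E]$ form a base of a topology $\tau$ on $Z$, finer than the product topology. In this section, category refers to $\tau$, and ``Borel'' refers to the product topology.

\begin{definition}
For $A\subseteq Z$, write $(s,E)\Vdash A$ if $[s,E]\setminus A$ is meager.
\end{definition}

\begin{proposition}\label{baire}
The space $(Z,\tau)$ is Baire. Moreover, a countable union $\bigcup_jA_j$ of Borel sets is non-meager in $[s,E]$ if and only if there are $j,u,E'$ such that $E\cap K_u=\emptyset$ and $(s\cat u,E')\Vdash A_j$.
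\end{proposition}

\begin{proof}
Appending empty sets to $s$ shrinks $[s,E]$, so every non-empty $\tau$-open set contains basic sets $[t,E']$ with $t$ arbitrarily long. A decreasing sequence of basic sets $[t_l,E_l]$ with $\lh(t_l)\to\infty$ has the common point $\bigcup_lt_l$. Therefore $\tau$ is Baire.

If $\bigcup_jA_j$ is non-meager in $[s,E]$, then some $A_j$ is comeager in a basic subset of $[s,E]$. We may take this subset of the form $[s\cat u,E']$, and then $E\cap K_u=\emptyset$ by \eqref{meet}. Conversely, given such $j,u,E'$, the set $A_j$ is comeager in $[s\cat u,E\cup E']$, a non-empty open subset of $[s,E]$.
\end{proof}

Let $B\subseteq W\times Z\times X$ be Borel. For $p=(w,x)$ put $B_p=\{z:(w,z,x)\in B\}$. We identify a tuple in $M^r$ with the set of its entries; $M^0$ consists of the empty tuple. For compact $L\subseteq M^r$ define
\begin{align*}
B^{s,L}&=\{p:(s,E)\Vdash B_p\text{ for some }E\in L\},\\
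B^{s}&=\{p:(s,E)\Vdash B_p\text{ for some finite }E\subseteq M\}.
\end{align*}
Note that $B^s$ is the union of the countably many sets $B^{s,L}$ with $L=(K_u)^r$. The first of our two lemmas says that quantifying over $L$ costs nothing.

\begin{lemma}\label{transfer}
If $B\in\bP^{W\times Z}_k$ and $L\subseteq M^r$ is compact, then $B^{s,L}\in\bP^W_k$.
\end{lemma}

\begin{proof}
Suppose that $B^c=\bigcup_jB_j$ with each $B_j$ Borel. Put
$$L_u=\{E\in L:E\cap K_u=\emptyset\},$$
an open subset of $L$. By Proposition~\ref{baire}, $p\notin B^{s,L}$ if and only if $L$ is covered by those $L_u$ for which $p\in B_j^{s\cat u}$ for some $j$. Since $L$ is compact,
\begin{equation}\label{formula}
(B^{s,L})^c=\bigcup_F\ \bigcap_{(j,u)\in F}B_j^{s\cat u},
\end{equation}
where $F$ ranges over the finite sets of pairs $(j,u)$ with $L=\bigcup_{(j,u)\in F}L_u$. There are countably many such $F$.

First take $X$ to be a point. Consider the Borel sets $A\subseteq W\times Z$ such that $A^{s,L}$ is Borel for all $s$ and $L$. Every Borel rectangle $A=A'\times A''$ is among them, because $A^{s,L}$ is $A'$ or $\emptyset$. By \eqref{formula}, they are closed under the operation $(A_j)_j\mapsto(\bigcup_jA_j)^c$, hence under complements and countable unions. So $A^{s,L}$ and $A^s$ are Borel for every Borel $A\subseteq W\times Z$.

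For general $X$ we use induction on $k$. If $k=1$, we can take $B_j=A_j\times U_j$ with $A_j\subseteq W\times Z$ Borel and $U_j\subseteq X$ open. Then $B_j^t=A_j^t\times U_j\in\bS^W_1$ for all $t$. If $k>1$, we can take $B_j\in\bP^{W\times Z}_{k-1}$, and the induction hypothesis gives $B_j^t\in\bS^W_k$ for all $t$. In both cases \eqref{formula} shows that $(B^{s,L})^c\in\bS^W_k$.
\end{proof}

For $z\in Z$ define $J_z:Y\to2^\omega$ by
$$J_z(y)(i)=1\iff(i,y)\in O_z.$$
This function is $\bS^0_2$-measurable. Given $g:W\times X\to Y$, define
$$g^*:(W\times Z)\times X\to2^\omega,\qquad g^*(w,z,x)=J_z(g(w,x)).$$
If $g$ is Borel then so is $g^*$, since $\{(z,e):e\in O_z\}$ is open in $Z\times M$. The second lemma turns a decomposition of $g^*$ into a decomposition of $g$ that is better by one level.

\begin{lemma}\label{step}
Let $1\le k<n$, and let $g:W\times X\to Y$ be $\bS^W_n$-measurable. If $g^*\in\dec^{W\times Z}(k+1,n)$, then $g\in\dec^W(k,n)$.
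\end{lemma}

\begin{proof}
Cover $W\times Z\times X$ by $\bP^{W\times Z}_{n-1}$ sets $D_j$ ($j<\omega$) on which $g^*$ is $\bS^{W\times Z}_{k+1}$-measurable. There are then $\bP^{W\times Z}_k$ sets $B_{j,i,l}$ such that, for all $p\in W\times X$ and all $z\in(D_j)_p$,
\begin{equation}\label{B}
(i,g(p))\notin O_z\iff z\in\bigcup_l(B_{j,i,l})_p.
\end{equation}

Fix a countable base of $Y$. Consider any $j,i,l<\omega$, any $s\in\mathcal B^{<\omega}$, any basic open $V\subseteq Y$, and any $L=(K_u)^r$ with $K_u$ disjoint from $\{i\}\times\overline V$. Write $D=D_j$ and $B=B_{j,i,l}$. For closed $C\subseteq Y$ let
$$R(C)=B^{s,\,(\{i\}\times(C\cap\overline V))\times L}.$$
That is, $p\in R(C)$ if and only if $(s,E\cup\{(i,y)\})\Vdash B_p$ for some $y\in C\cap\overline V$ and $E\in L$. Put
$$Q=g^{-1}(V)\cap D^{s,L}\cap R(Y).$$
By Lemma~\ref{transfer}, $R(C)\in\bP^W_k$ and $Q\in\bS^W_n$. We show that these countably many sets $Q$ witness $g\in\dec^W(k,n)$.

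\smallskip
\emph{The sets $Q$ cover $W\times X$.} Fix $p$. The sets $(D_j)_p$ cover $Z$, so by Proposition~\ref{baire} we have $(t,E_0)\Vdash(D_j)_p$ for some $j,t,E_0$. Since $E_0\cup K_t$ is compact, there is $i$ such that $e=(i,g(p))$ lies outside it. Every $z\in[t,E_0\cup\{e\}]$ satisfies $e\notin O_z$. By \eqref{B}, the set $\bigcup_l(B_{j,i,l})_p$ is therefore comeager in $[t,E_0\cup\{e\}]$. Proposition~\ref{baire} now gives $l,v,E'$ with $E_0\cap K_v=\emptyset$ and $(t\cat v,E')\Vdash(B_{j,i,l})_p$.

Put $s=t\cat v$ and $E=(E_0\cup E')\setminus\{e\}$. Then $[s,E]\subseteq[t,E_0]$ and $[s,E\cup\{e\}]\subseteq[s,E']$, so
$$(s,E)\Vdash(D_j)_p\quad\text{and}\quad(s,E\cup\{e\})\Vdash(B_{j,i,l})_p.$$
As $e\notin E$, we can choose a basic $V\ni g(p)$ and then $u$ so that $K_u$ contains $E$ and misses $\{i\}\times\overline V$. With $L=(K_u)^{|E|}$, the corresponding set $Q$ contains $p$.

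\smallskip
\emph{The function $g$ is $\bS^W_k$-measurable on each $Q$.} Let $p\in Q$. We claim that
\begin{equation}\label{value}
\text{if }E\in L\text{ and }(s,E\cup\{(i,y)\})\Vdash B_p,\text{ then }y=g(p).
\end{equation}
Suppose that $y\ne g(p)$. Pick $E_0\in L$ with $(s,E_0)\Vdash D_p$, and put $E_1=E\cup E_0\cup\{(i,y)\}$. Then $(s,E_1)\Vdash D_p\cap B_p$. Since $g(p)\in V$, the point $e=(i,g(p))$ is not in $K_u$, so $e\notin E_1$. Choose $N\in\mathcal B$ with $e\in N$ and $\overline N\cap E_1=\emptyset$. The non-empty open set $[s\cat N,E_1]$ is contained in $[s,E_1]$, so it contains some $z\in D_p\cap B_p$. Then $e\notin O_z$ by \eqref{B}, whereas $e\in N\subseteq O_z$. This proves \eqref{value}.

By \eqref{value}, $p\in R(C)$ implies $g(p)\in C$. Conversely, $p\in R(Y)$, and by \eqref{value} this is witnessed by $y=g(p)$; so $g(p)\in C$ implies $p\in R(C)$. Thus $g^{-1}(C)$ agrees on $Q$ with the $\bP^W_k$ set $R(C)$, for every closed $C$.
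\end{proof}

\begin{theorem}\label{param}
Let $X$ be analytic, $W$ Polish, $Y$ compact, and $1\le m\le n<\omega$. If $g:W\times X\to Y$ is Borel and $g_w^{-1}\bS^0_m\subseteq\bS^0_n$ for all $w\in W$, then $g\in\dec^W(n-m+1,n)$.
\end{theorem}

\begin{proof}
We fix $X$ and $n$ and use induction on $m$, for all $W$, $Y$ and $g$ at once. By Corollary~\ref{uniform}, $g$ is $\bS^W_n$-measurable. This settles the case $m=1$.

Let $m>1$. Since $J_z$ pulls $\bS^0_{m-1}$ sets back to $\bS^0_m$ sets, every section $g^*_{w,z}=J_z\circ g_w$ pulls $\bS^0_{m-1}$ sets back to $\bS^0_n$ sets. The induction hypothesis gives $g^*\in\dec^{W\times Z}(n-m+2,n)$. Now apply Lemma~\ref{step} with $k=n-m+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $f\in\dec(\bS^0_{n-m+1},\bD^0_n)$, the preimage of a $\bS^0_m$ set is relatively $\bS^0_n$ in each of countably many $\bD^0_n$ pieces, and so it is $\bS^0_n$.

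Conversely, suppose that $f^{-1}\bS^0_m\subseteq\bS^0_n$; in particular $f$ is Borel. Embedding $Y$ in the Hilbert cube affects neither the hypothesis nor the conclusion, so we may assume that $Y$ is compact. Theorem~\ref{param}, with $W$ a point, and Proposition~\ref{cover} give $f\in\dec(\bS^0_{n-m+1},\bD^0_n)$.
\end{proof}

\section{Louveau's theorem for $n<\omega$}

This section contains nothing new, and a reader who knows Theorem~\ref{louveau} may stop here. We recall Louveau's argument from \cite{louveau}, so that the whole proof can be seen. It uses four standard facts about recursively presented Polish spaces, together with their relativizations (see \cite{louveau} and \cite[Chapter 4]{mosch}).
\begin{enumerate}
\item[(E1)] The $\Sigma^1_1$ subsets of $X$ form a base of a Baire topology finer than the original one, the Gandy--Harrington topology.
\item[(E2)] Every $\Pi^1_1$ subset of $X\times\omega$ has a $\Pi^1_1$ uniformization, and disjoint $\Sigma^1_1$ sets are separated by a $\Delta^1_1$ set.
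\item[(E3)] The $\Delta^1_1$ subsets of $\omega^k$ can be listed as $(\alpha^i)_{i\in I}$, with $I\subseteq\omega$, so that ``$i\in I$ and $v\in\alpha^i$'' and ``$i\in I$ and $v\notin\alpha^i$'' are $\Pi^1_1$ relations.
\item[(E4)] If $P$ is $\Pi^1_1$ and for each $w$ there is $\alpha\in\Delta^1_1(w)$ with $P(w,\alpha)$, then some Borel map $w\mapsto\alpha(w)$ satisfies $P(w,\alpha(w))$ for all $w$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{louveau}]
After relativizing, $W$ and $X$ are recursively presented and $A,B$ are $\Sigma^1_1$. Let $(U_j)$ be the standard base of $X$. A set $\alpha\subseteq\omega^k$ codes a $\bS^0_k$ set $S(\alpha)$ by
$$S(\alpha)=\bigcup_{j\in\alpha}U_j\quad(k=1),\qquad S(\alpha)=\bigcup_jS(\alpha_j)^c\quad(k>1),$$
where $\alpha_j=\{v:(j,v)\in\alpha\}$. If $w\mapsto\alpha(w)\subseteq\omega^n$ is Borel, then $\{(w,x):x\in S(\alpha(w))\}$ is $\bS^W_n$. The condition $A_w\subseteq S(\alpha)\subseteq B_w^c$ is $\Pi^1_1$. So by (E4) it suffices to satisfy it, for each $w$, with some $\alpha\subseteq\omega^n$ in $\Delta^1_1(w)$. Fix $w$ and work relative to it. Category now refers to the topology of (E1), in which a meager $\Sigma^1_1$ set is empty.

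Call $S(\alpha)$ a \emph{$k$-set} if $\alpha\subseteq\omega^k$ is $\Delta^1_1$. The complement of a $k$-set is a $(k+1)$-set. For a $\Sigma^1_1$ set $H\subseteq X$, let $H^{[k]}$ be the set of points that lie in no $k$-set disjoint from $H$.

\smallskip
(a) \emph{The set $H^{[k]}$ is $\Sigma^1_1$. If a $\Sigma^1_1$ set $G$ misses $H^{[k]}$, then a single $k$-set contains $G$ and misses $H$.}

By (E3), the set $I'=\{i\in I:S(\alpha^i)\cap H=\emptyset\}$ and the relation ``$i\in I'$ and $x\in S(\alpha^i)$'' are $\Pi^1_1$. The projection of this relation to $X$ is the complement of $H^{[k]}$, which gives the first assertion. Uniformize the relation by (E2). The indices chosen for points of $G$ form a $\Sigma^1_1$ subset of $I'$, so they lie in a $\Delta^1_1$ set $I''\subseteq I'$. Then $\bigcup_{i\in I''}S(\alpha^i)$ is the required $k$-set.

\smallskip
(b) \emph{If $H$ is $\Sigma^1_1$, $T$ is $\bS^0_k$, and $H\cap T$ is meager, then $H^{[k]}\cap T$ is meager.}

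For $k=1$, the set $H\cap T$ is open in the topology of (E1), hence empty. As $T$ is a union of $1$-sets, it misses $H^{[1]}$. Assume (b) for $k$, and suppose that it fails for $k+1$. Then there are a $\bP^0_k$ set $P\subseteq T$ and a non-empty $\Sigma^1_1$ set $G\subseteq H^{[k+1]}$ with $G\setminus P$ meager. By the induction hypothesis $G^{[k]}\setminus P$ is meager. So the $\Sigma^1_1$ set $G^{[k]}\cap H$ is meager, hence empty. By (a), some $k$-set contains $H$ and misses $G$. Its complement is a $(k+1)$-set that contains $G$ and misses $H$, contrary to $\emptyset\ne G\subseteq H^{[k+1]}$.

\smallskip
Finally, let $T\in\bS^0_n$ contain $A_w$ and miss $B_w$. By (b), the $\Sigma^1_1$ set $A_w\cap(B_w)^{[n]}$ is meager, hence empty. By (a), some $n$-set contains $A_w$ and misses $B_w$.
\end{proof}

\end{document}
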